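\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Quasi-polynomial bounds for rational points]
{Quasi-polynomial bounds for rational points on curves of genus at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11D45, 11G30; Secondary 11G50, 14G05}
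\keywords{Determinant method, Mordell conjecture, rational points of bounded height, unipotent torsors}

\begin{document}

\begin{abstract}
We prove that a plane curve over $\QQ$ of degree $d$, height $H$ and geometric genus at least two has at most $(dHA)^{c(\log A)^4}$ rational points of height at most $(dH)^A$, where $c$ is an absolute constant. Combined with a recently announced effective form of the Mordell conjecture, this bounds the number of all its rational points by $(dH)^{c(\log d)^4}$. For every curve of positive genus, we also lower Heath-Brown's exponent $2/d$ by a constant multiple of $d^{-3}$. The proofs use neither descent nor the Mordell--Weil group. We lift the rational points to a bundle of affine spaces of large dimension over the curve, and apply the determinant method there.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the dependence on the degree in upper bounds for rational points on curves, which form the base case of dimension growth results.

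The uniform dimension growth conjecture is known in degrees other than $3$ by \cite{HB}, \cite{Sal}, and a proof in degree $3$ is given in the preprint \cite{HL}. The companion question on plane curves, raised by Cluckers, D\`ebes, Hendel, Nguyen and Vermeulen \cite[Conjecture 1.8]{CDHNV} following Schmidt \cite{Sch}, predicts far fewer points than the determinant method allows. We show that the determinant method can be made sensitive to the genus, while keeping its good dependence on the degree.

Let $f\in\ZZ[T,Y]$ be absolutely irreducible of degree $d$. Let $H$ be the largest absolute value of its coefficients, and let $g$ be the geometric genus of the curve $f=0$. For a fraction in lowest terms put $\hgt(a/b)=\max(|a|,|b|)$, and write
\[
N(f,B)=\#\{(t,y)\in\QQ^2 : f(t,y)=0,\ \hgt(t)\le B,\ \hgt(y)\le B\}.
\]

Two kinds of bounds are known. The determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB} gives $N(f,B)\le d^{O(1)}B^{O(1/d)}$, see \cite{CCDN}, \cite{BCN}. This is polynomial in $d$, but it does not use the genus. For $g\ge2$ there are also bounds independent of $B$ in terms of the Mordell--Weil rank of the Jacobian, see \cite{DGH}. The rank is estimated by a descent over a field whose degree is in general exponential in $g$, and one obtains a power of $H$ whose exponent is at least exponential in $g$. For instance, R\'emond's explicit bound \cite{Rem} has the exponent $2^{3^{d^2}}$. Our main result is the following.

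\begin{thm}[Genus at least two]\label{thm:main}
There is an absolute constant $c$ such that for all $f$ as above with $g\ge 2$, and all $A\ge2$, one has
\[
N\big(f,(dH)^A\big)\le (dHA)^{c(\log A)^4}.
\]
In particular, $N(f,B)\le (dH\log B)^{c(\log\log B)^4}$ for all $B\ge16$.
\end{thm}

The theorem is unconditional and $c$ is effective. The point is that $c$ depends on neither $d$ nor $g$. For example, when $A=d^2$ the exponent is $O((\log d)^4)$, where the usual determinant method gives $O(d)$.

\subsection{Counting all rational points}
To let $B$ go to infinity one needs a bound for the heights of the points.

\begin{hyp}[Polynomial effective Mordell]\label{hyp:EM}
There is an absolute constant $\kappa\ge1$ such that, whenever $g\ge2$, the coordinates of all rational zeros of $f$ have height at most $(dH)^{d^\kappa}$.
\end{hyp}

Such a bound has recently been announced, with a proof checked in Lean. We quote it from \cite[Assumption 1]{Cub}: the logarithmic heights of the coordinates are at most $(15d)^{2\cdot10^9}(1+\log H)+(15d)^{4\cdot10^{16}}$. We have not verified that proof, and therefore keep the statement as a hypothesis. It is used only for the next result.

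\begin{cor}[Quasi-polynomial Mordell bound]\label{cor:all}
Assume Hypothesis \ref{hyp:EM}. There is an absolute constant $c$ such that for all $f$ with $g\ge2$ one has
\[
\#\{(t,y)\in\QQ^2: f(t,y)=0\}\le (dH)^{c(\log d)^4}.
\]
\end{cor}

Thus a curve of genus at least two with bounded coefficients has at most $\exp(O((\log d)^5))$ rational points. Hypothesis \ref{hyp:EM} and the earlier counting results give only $\exp(d^{O(1)})$. By \cite{CHM}, the Bombieri--Lang conjecture, a proof of which is announced in \cite{OAI}, implies a bound depending on $g$ alone. The argument of \cite{CHM} does not control the growth in $g$, which is the issue here, and we use neither work.

\subsection{Curves of positive genus}
The simplest case of our construction also applies in genus one.

\begin{thm}\label{thm:one}
There is an absolute constant $c$ such that for all $f$ with $g\ge1$, and all integers $\rho\ge2$, one has
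\[
N\big(f,(dH)^{d\rho^2}\big)\le(dH\rho)^{c\rho}.
\]
\end{thm}

For a curve $C\subset\PP^2_\QQ$, let $N(C,B)$ be the number of its rational points of height at most $B$. Heath-Brown's bound $N(C,B)\ll_{d,\varepsilon}B^{2/d+\varepsilon}$ is essentially sharp for rational curves. Ellenberg and Venkatesh \cite{EV} lowered the exponent by some $\delta(d)>0$ in positive genus, see also \cite{HBT} for $d=3$. Their saving comes from a descent, whose cost is exponential in the genus. We obtain a saving of polynomial size.

\begin{cor}\label{cor:exp}
There is an absolute constant $\delta>0$ such that for every geometrically integral curve $C\subset\PP^2_\QQ$ of degree $d$ and positive geometric genus, and all $B\ge1$, one has
\[
N(C,B)\ll_d B^{2/d-\delta/d^3}.
\]
\end{cor}

\begin{remark}
We do not prove Schmidt's conjecture or Conjecture 1.8 of \cite{CDHNV}, which ask for a bound $O_{d,\varepsilon}(B^\varepsilon)$ independent of $H$. For $g\ge2$ and $0<\varepsilon\le1/2$, Theorem \ref{thm:main} gives
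$N(f,B)\le(dH)^{O((\log 1/\varepsilon)^5)}B^\varepsilon$.
\end{remark}

\subsection{The method}
A non-zero class in $H^1(X,\cO_X)$, where $X$ is the smooth model of the curve, is represented by a function which has no partial fraction decomposition with respect to $T=0$ and $T=\infty$. Its value at a rational point is a rational number, and this number does have such a decomposition. The terms provide a new coordinate for the point. When $g\ge2$ the procedure can be iterated, and it lifts the rational points to a variety of any desired dimension $r+1$.

On this variety we construct about $D^r$ functions of degree $D$, whose values involve only a fixed power of $B$. The determinant method would need $D^{r+1}$ functions, but the resulting loss is a factor $D^{1/(r+1)}$ in the exponent, which is bounded once $r$ has the order of $\log D$. On proper subvarieties there is no loss at all (Proposition \ref{prop:hilbert}). This last fact is where the genus is used.

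For $g=r=1$ our variety is Serre's example of a surface without non-constant regular functions \cite[Ch.~VI, \S3]{Har}, that is, the universal vector extension of an elliptic curve. Vector extensions have long been used in transcendence and algebraization, see e.g.\ \cite{Bos}. The passage to a non-abelian unipotent tower is inspired by Kim's method \cite{Kim}, although no Galois cohomology occurs here. The induction on dimension in Section \ref{sec:det} follows the pattern of Pila and Wilkie \cite{PW}, and finds smooth strata by repeated differentiation, as in \cite{GV}.

\subsection*{Notation}
Constants implied by $O$ and $\ll$ are absolute unless a subscript indicates otherwise. The \emph{length} of a polynomial over $\ZZ$ is the sum of the absolute values of its coefficients. Its \emph{size} is the maximum of its degree and the logarithm of its length.

\section{Preliminaries}\label{sec:prelim}

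Fix $f$ with $g\ge1$, and put $m=\deg_Tf$ and $n=\deg_Yf$. Exchanging the variables if needed, we assume $2\le m\le n$, so that $n\le d\le2n$. Let $X$ be the smooth projective model of the curve over $\CC$, with function field $K$. It is covered by the affine open sets $X_0=\{T\ne\infty\}$ and $X_\infty=\{T\neq0\}$.

We use the ring attached to a binary form, see \cite{Nak}, \cite{Woo}. Write $f=\sum_{i=0}^n a_i(T)Y^{n-i}$, put $a_i=0$ for $i>n$, and define elements of $K$ by
\[
\zeta_0=1,\qquad \zeta_j=a_0Y^j+a_1Y^{j-1}+\dots+a_{j-1}Y\quad(j\ge1).
\]
Then $\zeta_0,\dots,\zeta_{n-1}$ is a basis of $K$ over $\CC(T)$, while $\zeta_n=-a_n$ and $\zeta_j=0$ for $j>n$. Put
\[
\cA=\bigoplus_{j=0}^{n-1}\ZZ[T^{\pm1}]\zeta_j,\quad
\cA_0=\bigoplus_{j=0}^{n-1}\ZZ[T]\zeta_j,\quad
\cA_\infty=\ZZ[T^{-1}]\oplus\bigoplus_{j=1}^{n-1}\ZZ[T^{-1}]T^{-m}\zeta_j .
\]
Let $\Lambda$ be twice the length of $f$, so that $2\le\Lambda\le(d+1)(d+2)H$. Define a norm on $\cA$ by
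\[
\Big\|\sum_{i}\sum_{j=0}^{n-1}c_{ij}T^i\zeta_j\Big\|=\sum_i|c_{i0}|+\Lambda\sum_{i}\sum_{j=1}^{n-1}|c_{ij}|.
\]
An element $h\in\cA_0$ is represented by a polynomial in $\ZZ[T,Y]$ of length at most $\|h\|$.

\begin{lem}\label{lem:ring}
The sets $\cA$, $\cA_0$, $\cA_\infty$ are rings, and $\|hh'\|\le\|h\|\,\|h'\|$. Let $P=(t,y)$ be a rational zero of $f$, with $t=a/b\neq0$ in lowest terms.
\begin{enumerate}
\item If $h\in\cA_0$ then $h(P)\in\ZZ[1/b]$, and $|h(P)|\le\|h\|$ when $|t|\le1$.
\item If $h\in\cA_\infty$ then $h(P)\in\ZZ[1/a]$, and $|h(P)|\le\|h\|$ when $|t|\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
For $j,l\ge1$ one has $Y^l\zeta_j=\zeta_{j+l}-\sum_{e=1}^la_{j+l-e}Y^e$. Multiplying by $a_{i-l}$ and summing over $1\le l\le i$ gives
\[
\zeta_i\zeta_j=\sum_{l=1}^i a_{i-l}\zeta_{j+l}-\sum_{l=1}^ia_{i+j-l}\zeta_l\qquad(i,j\ge1).
\]
Each of the two sums lies in $\cA_0$ and has norm at most $\Lambda^2/2$. Hence $\cA_0$ and $\cA$ are rings, and the norm is submultiplicative.

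Elements $h\in\cA_0$ are integral over $\ZZ[T]$. So the rational number $h(P)$ is integral over $\ZZ[1/b]$, and lies in this ring. Suppose that $|t|\le1$ and $1\le j<n$. If $|y|\le1$, then $|\zeta_j(P)|\le\Lambda$ by definition. If $|y|>1$, the same bound follows from $\zeta_j=-(a_j+a_{j+1}Y^{-1}+\dots+a_nY^{j-n})$. This proves (1). The statements on $\cA_\infty$ follow by applying the above to $T^{-m}f$, viewed as a polynomial in $T^{-1}$ and $Y$.
\end{proof}

By integrality, $\cA_0\subset\cO(X_0)$ and $\cA_\infty\subset\cO(X_\infty)$. Recall that
\[
H^1(X,\cO_X)=\cO(X_0\cap X_\infty)\big/\big(\cO(X_0)+\cO(X_\infty)\big)
\]
has dimension $g$ over $\CC$.

\begin{lem}\label{lem:span}
The classes of the functions $T^{-i}\zeta_j$, with $1\le i<m$ and $1\le j<n$, span $H^1(X,\cO_X)$.
\end{lem}

\begin{proof}
The modules $\cA_0\otimes\CC$ and $\cA_\infty\otimes\CC$ glue to a coherent subsheaf of full rank of the direct image of $\cO_X$ under $T:X\to\PP^1$. The quotient has finite support, and so has no first cohomology. Therefore $\cA\otimes\CC$ maps onto $H^1(X,\cO_X)$. The basis elements of $\cA$ not listed in the lemma lie in $\cA_0$ or in $\cA_\infty$.
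\end{proof}

Among the functions of Lemma \ref{lem:span}, fix $\phi$ with non-zero class. If $g\ge2$, fix a second one, $\psi$, such that the classes of $\phi$ and $\psi$ are linearly independent. Both have norm $\Lambda$ and lie in $T^m\cA_\infty$.

\section{Lifting to an affine bundle}\label{sec:lift}

In this section we construct the functions and the points to which the determinant method will be applied. Fix integers $r\ge1$ and $D\ge1$, with $r=1$ if $g=1$. Terms involving $\psi$ are to be omitted when $r=1$.

\subsection{The bundle}
Let $z=(z_1,\dots,z_r)$ be variables. Give $z_1$ weight $1$, and give $z_i$ weight $i-1$ for $i\ge2$. Write $w(\alpha)$ for the weight of the monomial $z^\alpha$ and $|\alpha|$ for its degree, so that $|\alpha|\le w(\alpha)\le r|\alpha|$. The \emph{top part} of a non-zero element of $K[z]$ is its homogeneous part of largest weight. Let $\tau$ be the $K$-algebra automorphism of $K[z]$ given by
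\[
\tau z_1=z_1+\phi,\qquad \tau z_i=z_i+\psi z_1^{i-2}\quad(2\le i\le r).
\]
It preserves each ring $\cA[z_1,\dots,z_i]$, and $\tau-1$ lowers weights. Gluing $X_0\times\Aff^r$ to $X_\infty\times\Aff^r$ by $\tau$ gives a bundle of affine spaces over $X$. The next lemma says that all regular functions on it are constant.

\begin{lem}\label{lem:const}
If $F\in\cO(X_0)[z]$ and $\tau^{-1}F\in\cO(X_\infty)[z]$, then $F\in\CC$.
\end{lem}

\begin{proof}
Assume $F\ne0$. The polynomials $F$ and $\tau^{-1}F$ have the same top part $R$, say of weight $e$. Its coefficients are regular on $X$, so $R\in\CC[z]$. Suppose that $e\ge1$. Comparing the parts of weight $e-1$ in $F=\tau(\tau^{-1}F)$, we find that
\[
\phi\,\frac{\partial R}{\partial z_1}+\psi\sum_{i=2}^rz_1^{i-2}\frac{\partial R}{\partial z_i}
\]
has all its coefficients in $\cO(X_0)+\cO(X_\infty)$. By the choice of $\phi$ and $\psi$, both $\partial R/\partial z_1$ and the sum vanish. Thus $R$ does not involve $z_1$, and comparing powers of $z_1$ in the sum gives $\partial R/\partial z_i=0$ for all $i$. This contradicts $e\ge1$.
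\end{proof}

\subsection{Auxiliary functions}
Put
\[
\cB=\{T^i\zeta_j:0\le i,j<n\}\cup\{T^{2n}\}\subset\cA_0\cap T^{2n}\cA_\infty,\qquad W=3rD\Lambda .
\]
The essential feature of the following lemma is that the exponent $2n$ does not depend on $D$.

\begin{lem}\label{lem:functions}
For every $h\in\cB$ and every $\alpha$ with $|\alpha|\le D$, there are $G_{h,\alpha}\in\cA_0[z]$ and $G^\infty_{h,\alpha}\in\cA_\infty[z]$ with
\[
G_{h,\alpha}=T^{2n}\,\tau G^\infty_{h,\alpha},
\]
such that the following hold.
\begin{enumerate}
\item The top part of $G_{h,\alpha}$ is $hz^\alpha$. If $z^\alpha$ involves only $z_1,\dots,z_i$, then so does $G_{h,\alpha}$.
\item For both $G_{h,\alpha}$ and $G^\infty_{h,\alpha}$, the sum of the norms of the coefficients is at most $W^{2rD}$.
\item $G_{h,\alpha}$ is represented by a polynomial in $\ZZ[T,Y,z]$ of degree at most $5drD$ and length at most $W^{2rD}$.
\end{enumerate}
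\end{lem}

\begin{proof}
Let $\pi$ be the projection of $\cA$, with kernel $\cA_0$, onto the span of the $T^i\zeta_j$ with $i<0$ and $0\le j<n$. It does not increase norms, and its image lies in $T^{2n}\cA_\infty$. Let $\pi$ act on $\cA[z]$ coefficientwise, and put
\[
\Psi=\sum_{l\ge0}\big(-\pi(\tau-1)\big)^l(hz^\alpha).
\]
The sum is finite because $\tau-1$ lowers weights. We have $\Psi=hz^\alpha-\pi(\tau-1)\Psi$, so that $\Psi\in T^{2n}\cA_\infty[z]$. Applying $\pi$ to this identity gives $\pi\tau\Psi=0$, that is, $\tau\Psi\in\cA_0[z]$. Take $G_{h,\alpha}=\tau\Psi$ and $G^\infty_{h,\alpha}=T^{-2n}\Psi$. Property (1) is clear.

For (2), extend the norm to $\cA[z]$ by $\|\sum c_\beta z^\beta\|=\sum\|c_\beta\|W^{w(\beta)}$. It remains submultiplicative, and $\|\tau z_i-z_i\|=(\Lambda/W)\|z_i\|$. On polynomials of weight at most $rD$, the operator $\tau-1$ therefore multiplies norms by at most
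\[
(1+\Lambda/W)^{rD}-1\le e^{1/3}-1<1/2 .
\]
Hence $\|\Psi\|\le2\Lambda W^{rD}$ and $\|\tau\Psi\|\le3\Lambda W^{rD}\le W^{2rD}$.

Finally, since $\phi,\psi\in T^m\cA_\infty$, the coefficients of $\tau\Psi$ lie in $\cA_0\cap T^{2n+mrD}\cA_\infty$. They are thus combinations of the $T^i\zeta_j$ with $0\le i\le2n+mrD$. The total degree is at most $2n+mrD+d+rD\le5drD$, and (3) follows.
\end{proof}

Let $\cG$ be the set of all products $G_{h,\alpha}G_{h',\beta}$, with $h,h'\in\cB$ and $|\alpha|,|\beta|\le D$. It contains each $G_{h,\alpha}$, because $G_{1,0}=1$.

\subsection{Restricting to subvarieties}
On a proper subvariety, however large its degree, $\cG$ provides as many functions as there are polynomials of degree at most $D$ on an affine space of the same dimension.

\begin{prop}\label{prop:hilbert}
Let $Z\subset X_0\times\Aff^r$ be an irreducible closed subvariety of dimension $j$. The $\CC$-span of the restrictions to $Z$ of the elements of $\cG$ has dimension at least
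\[
\binom{D+j}{j}\ \text{ if } j\le r,\qquad\quad n^2\binom{D+r}{r}\ \text{ if } j=r+1 .
\]
\end{prop}

\begin{proof}
The $G_{h,\alpha}$ are linearly independent over $\CC$, since their top parts are. This settles the case $j=r+1$.

Assume $j\le r$. Let $Z_i$ be the closure of the projection of $Z$ to $X_0\times\Aff^i$, with coordinates $z_1,\dots,z_i$. Choose $i\ge0$ minimal such that $Z_i\ne X_0\times\Aff^i$. Then $\dim Z_i=i$.

We claim that, for $h=1$ or for $h=T^{2n}$, the $\binom{D+i}{i}$ functions $G_{h,\alpha}$ with $z^\alpha$ a monomial in $z_1,\dots,z_i$ are linearly independent on $Z_i$. For $i=0$ take $h=1$. For $i\ge1$ the variety $Z_i$ dominates $X_0$, and its generic fibre is cut out by an irreducible polynomial $F\in K[z_1,\dots,z_i]$. Suppose that the claim fails for both values of $h$.

From $h=1$ we get a multiple $G=FF'$ of $F$ which lies in $\cO(X_0)[z]$ and whose top part is a non-zero element of $\CC[z]$. As $\CC$ is algebraically closed, the factors over $K$ of this top part are defined over $\CC$ up to scalars. So after rescaling we may assume that the top parts of $F$ and $F'$ lie in $\CC[z]$. For $P\in X$, let $\ord_P$ of a polynomial be the least order at $P$ of its coefficients. Then $\ord_PF\le0$ and $\ord_PF'\le0$. For $P\in X_0$, Gauss's lemma gives $\ord_PF+\ord_PF'=\ord_PG\ge0$. Hence $F\in\cO(X_0)[z]$.

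From $h=T^{2n}$ we see that $\tau^{-1}F$ divides a non-trivial linear combination of the $G^\infty_{h,\alpha}$. This combination lies in $\cO(X_\infty)[z]$ and has its top part in $\CC[z]$. The top part of $\tau^{-1}F$ equals that of $F$, so it also lies in $\CC[z]$. The same argument now gives $\tau^{-1}F\in\cO(X_\infty)[z]$. This contradicts Lemma \ref{lem:const}, and the claim is proved.

Next let $K'$ be the function field of $Z_i$. The generic fibre of $Z\to Z_i$ has dimension $j-i$, and is defined by a prime ideal of $K'[z_{i+1},\dots,z_r]$. Its initial ideal, for a monomial order refining the weight, also has dimension $j-i$. So there are $j-i$ of these variables such that no monomial $z^\beta$ in them belongs to the initial ideal. For such $\beta$ with $|\beta|\le D$, the image of $G_{1,\beta}$ in $K'[z_{i+1},\dots,z_r]$ has leading monomial $z^\beta$. These $\binom{D+j-i}{j-i}$ functions on $Z$ are therefore linearly independent over $K'$. Their products with the functions of the claim are linearly independent over $\CC$, and their number is
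\[
\binom{D+i}{i}\binom{D+j-i}{j-i}\ge\binom{D+j}{j}.\qedhere
\]
\end{proof}

\subsection{Lifting rational points}

\begin{lem}\label{lem:lift}
Let $P=(t,y)$ be a point counted by $N(f,B)$, with $t=a/b\neq0$ in lowest terms. There is $u\in\QQ^r$, with coordinates of height at most $(2\Lambda B^m)^r$, such that for all $G\in\cG$ one has
\[
b^{4n}G(P,u)\in\ZZ,\qquad |b^{4n}G(P,u)|\le B^{4n}W^{4rD}.
\]
\end{lem}

\begin{proof}
The numbers $\phi(P)$ and $\psi(P)$ lie in $\ZZ[1/ab]=\ZZ[1/a]+\ZZ[1/b]$. So we can successively choose $u_i\in\ZZ[1/b]$ and $v_i\in\ZZ[1/a]$ with
\[
v_1-u_1=\phi(P),\qquad v_i-u_i=\psi(P)u_1^{i-2}\quad(2\le i\le r).
\]
At each step we may add the same integer to $u_i$ and $v_i$. We use this to arrange that $|u_i|\le1$ if $|t|\le1$, and that $|v_i|\le1$ if $|t|>1$. Now
\[
b^{2n}G_{h,\alpha}(P,u)=a^{2n}G^\infty_{h,\alpha}(P,v).
\]
By Lemma \ref{lem:ring}, this number lies in $\ZZ[1/b]\cap\ZZ[1/a]=\ZZ$. Its absolute value is at most $B^{2n}W^{2rD}$, by Lemmas \ref{lem:ring} and \ref{lem:functions}(2), applied to the left side if $|t|\le1$ and to the right side otherwise. Taking products gives the assertions on $\cG$.

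It remains to bound the heights. For $1\le j<n$, Lemma \ref{lem:ring} shows in the same way that $b^m\zeta_j(P)=a^m(T^{-m}\zeta_j)(P)$ is an integer of absolute value at most $\Lambda B^m$. Hence $\phi(P)$ and $\psi(P)$ have height at most $\Lambda B^m$. The denominator of $u_i$ divides that of $v_i-u_i$, and $|u_i|\le1+|v_i-u_i|$. Therefore $\hgt(u_i)\le2\hgt(v_i-u_i)$, which gives the stated bound.
\end{proof}

\section{The determinant method in large dimension}\label{sec:det}

Since $r$ will grow with $A$, we need a form of the determinant method whose dependence on the dimension is singly exponential.

\begin{prop}\label{prop:det}
Let $s\ge2$, $E\ge1$ and $\Delta\ge\max(s,E)$ be integers, and let $V\ge1$ satisfy $V^E\le e^\Delta$. Let $F_1\in\ZZ[x_1,\dots,x_s]$, and put
\[
U=\{F_1=0,\ \partial F_1/\partial x_1\neq0\}\subset\Aff^s .
\]
Let $\Sigma\subset U(\QQ)$ and $\cG\subset\ZZ[x_1,\dots,x_s]$ be finite sets, and assume the following.
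\begin{enumerate}
\item[(a)] $F_1$ and the elements of $\cG$ have size at most $\Delta$, and the points of $\Sigma$ have coordinates of height at most $e^\Delta$.
\item[(b)] For each $x\in\Sigma$ there is an integer $b_x\neq0$ such that, for all $G\in\cG$, the number $b_xG(x)$ is an integer of absolute value at most $V^E$.
\item[(c)] On each irreducible closed subvariety of $U_\CC$ of dimension $j\ge1$, the restrictions of the elements of $\cG$ span a space of dimension at least $\binom{E+j}{j}$.
\end{enumerate}
Then $\#\Sigma\le V^{2s^2}\Delta^{O(s^4)}$.
\end{prop}

\begin{proof}
Assume that $\Sigma$ is non-empty. Put $\Delta_k=\Delta^{c_1sk}$, where $c_1$ is a large absolute constant. For $k=1,\dots,s$ we construct a non-empty set $\Sigma_k\subset\Sigma$ and integer polynomials $F_1,\dots,F_k$ of size at most $\Delta_k$, vanishing on $\Sigma_k$. After renumbering $x_2,\dots,x_s$, the determinant
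\[
J_k=\det(\partial F_a/\partial x_b)_{1\le a,b\le k}
\]
will have no zero on $\Sigma_k$, and we will have
\begin{equation}\label{eq:step}
\#\Sigma_k\le V^{2s+2}\Delta^{O(s^3)}\,\#\Sigma_{k+1}.
\end{equation}
This suffices. Indeed, the points of $\Sigma_s$ are isolated common zeros of $F_1,\dots,F_s$, so $\#\Sigma_s\le\Delta_s^s$ by B\'ezout's theorem. Start with $\Sigma_1=\Sigma$. Suppose that step $k<s$ is complete, and put $j=s-k$ and $M=\binom{E+j}{j}$.

\smallskip
\emph{Step 1: choosing a residue class.}
For $x\in\Sigma_k$, let $R_x\ne0$ be the product of the denominators of the coordinates of $x$ and the numerator of $J_k(x)$. The polynomial $J_k$ has degree at most $s\Delta_k$ and length at most $s!(\Delta_ke^{\Delta_k})^s$. Hence $\log|R_x|\le\Delta^{O(1)}\Delta_k$. By Chebyshev's estimates there is a number $Q$, with
\[
(sV)^2\le Q\le(sV)^2+\Delta^{O(1)}\Delta_k,
\]
such that for each $x$ some prime $p\in(Q,2Q]$ does not divide $R_x$. By the pigeonhole principle there are such a prime $p$ and a set $\Sigma'\subset\Sigma_k$ with
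\begin{equation}\label{eq:class}
\#\Sigma_k\le(2Q)^{s+1}\#\Sigma'\le V^{2s+2}\Delta^{O(s^3)}\#\Sigma',
\end{equation}
such that the points $x\in\Sigma'$ satisfy $p\nmid R_x$ and are all congruent modulo $p$.

\smallskip
\emph{Step 2: vanishing of determinants.}
We show that the integer matrix $(b_xG(x))$, with $x\in\Sigma'$ and $G\in\cG$, has rank less than $M$. Fix $x^0\in\Sigma'$. As $J_k(x^0)$ is a $p$-adic unit, Hensel's lemma expresses the first $k$ coordinates of every $x\in\Sigma'$ by fixed power series over $\ZZ_p$ in the $j$ quantities $x_b-x_b^0\in p\ZZ_p$, $b>k$. The same then holds for each $G(x)$.

Expand an $M\times M$ minor by multilinearity. Only terms involving $M$ distinct monomials in these $j$ quantities survive. The $M$ monomials of degree at most $E$ have average degree $jE/(j+1)\ge E/2$. So the minor has $p$-adic valuation at least $ME/2$. On the other hand $M\le(j+1)^E\le s^E$, so that its absolute value is at most
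\[
M^MV^{EM}\le(sV)^{EM}<p^{ME/2}.
\]
Hence the minor vanishes.

Let $I$ be the space of $\QQ$-linear combinations of $\cG$ which vanish on $\Sigma'$. It has codimension less than $M$ in the span of $\cG$. By (c), the common zero set of $I$ in $U_\CC$ contains no subvariety of dimension $j$, and so has dimension at most $j-1$.

By Cramer's rule, $I$ has a basis $\mathcal I$ consisting of combinations of at most $M$ elements of $\cG$, with integer coefficients bounded by $(sV)^{EM}$. Since $M\le(\Delta+1)^s$, these polynomials have size $\Delta^{O(s)}$. They have degree at most $\Delta$, so that $\#\mathcal I\le(\Delta+1)^s$.

\smallskip
\emph{Step 3: bounding the order of vanishing.}
Let $x\in\Sigma'$. Near $x$, the equations $F_1=\dots=F_k=0$ define a complex manifold $S\subset U(\CC)$ of dimension $j$, with coordinates $x_{k+1},\dots,x_s$. We claim that some $G\in\mathcal I$ restricts to a function on $S$ of order at most $\Delta^s$ at $x$.

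Choose $j-1$ general affine linear forms vanishing at $x$. They cut $S$ in a smooth curve germ $\Gamma$. By Step 2, these forms, together with $F_1$ and $\mathcal I$, generate an ideal $\mathfrak b$ of finite colength in the local ring of $\CC^s$ at $x$. Then $s$ general linear combinations of these generators still have an isolated zero at $x$. They have degree at most $\Delta$, so B\'ezout's theorem \cite[\S12.3]{Ful} bounds the colength of $\mathfrak b$ by $\Delta^s$. The image of $\mathfrak b$ in the local ring of $\Gamma$ is generated by $\mathcal I$, and also has colength at most $\Delta^s$. Thus some $G\in\mathcal I$ has order at most $\Delta^s$ on $\Gamma$, and hence on $S$. This bound does not involve the degrees of $F_2,\dots,F_k$.

\smallskip
\emph{Step 4: a new equation.}
For $k<b\le s$, define a derivation of $\ZZ[x_1,\dots,x_s]$ by
\[
\theta_bG=\det\frac{\partial(F_1,\dots,F_k,G)}{\partial(x_1,\dots,x_k,x_b)}.
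\]
In the coordinates on $S$ one has $(\theta_bG)|_S=J_k\cdot\partial(G|_S)/\partial x_b$.

Take $x$ and $G$ as in Step 3. Let $\nu$ be the order of $G|_S$ at $x$, so that $1\le\nu\le\Delta^s$, and let $G_\nu$ be the homogeneous part of degree $\nu$ of its Taylor series. Choose a multi-index $\beta=(\beta_{k+1},\dots,\beta_s)$ with $|\beta|=\nu-1$ and $\partial^\beta G_\nu\ne0$, and put
\[
F_{k+1}=\theta_{k+1}^{\beta_{k+1}}\cdots\theta_s^{\beta_s}G.
\]
The Taylor series of $F_{k+1}|_S$ at $x$ starts with the non-zero linear form $J_k(x)^{\nu-1}\partial^\beta G_\nu$. Hence $F_{k+1}(x)=0$, and $(\theta_bF_{k+1})(x)\ne0$ for some $b$.

There are at most $\Delta^{O(s^2)}$ triples $(G,\beta,b)$. Let $\Sigma_{k+1}$ consist of the points of $\Sigma'$ giving the most frequent triple, and renumber the variables so that $b=k+1$. Then $J_{k+1}=\theta_{k+1}F_{k+1}$ has no zero on $\Sigma_{k+1}$, and \eqref{eq:step} follows from \eqref{eq:class}.

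Finally, all polynomials met in forming $F_{k+1}$ have degree at most $\Delta'=\Delta+s\Delta_k\Delta^s$. Each of the at most $\Delta^s$ derivations multiplies the length by at most $s!(\Delta_ke^{\Delta_k})^s\Delta'$. So $F_{k+1}$ has size at most $\Delta^{O(s)}\Delta_k$, with an implied constant independent of $c_1$. This is at most $\Delta_{k+1}$ if $c_1$ is large enough, which completes the induction.
\end{proof}

\section{Proofs of the main results}

Both theorems are special cases of the following bound.

\begin{prop}\label{prop:general}
Assume $g\ge1$. Let $r\ge1$ and $\rho\ge2$ be integers, with $r=1$ if $g=1$. Then for $B=(dH)^{d\rho^{r+1}}$ one has
\[
N(f,B)\le(dH\rho^r)^{O(r^3\rho+r^4)}.
\]
\end{prop}

\begin{proof}
Put $L=\log(dH\rho^r)$, and take
\[
s=r+2,\qquad E=n^2\rho^r,\qquad D=2\rho E .
\]
Let $W$ and $\cG$ be as in Section \ref{sec:lift}. We regard the elements of $\cG$ as integer polynomials in $(x_1,\dots,x_s)=(Y,T,z_1,\dots,z_r)$, using Lemma \ref{lem:functions}(3). We will apply Proposition \ref{prop:det} with $F_1=f$, so that $U_\CC$ is a dense open subset of $X_0\times\Aff^r$.

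At most $d^2$ zeros of $f$ satisfy $T=0$ or $\partial f/\partial Y=0$. For every other point $P$ counted by $N(f,B)$, choose a lift $(P,u)$ as in Lemma \ref{lem:lift}. Let $\Sigma$ be the set of these lifts.

By Lemma \ref{lem:lift}, condition (b) holds with $V^E=B^{4n}W^{4rD}$. Since $d\le2n$ and $\log W\ll L$, we have
\[
\log V\le8\rho\log(dH)+8r\rho\log W\ll r\rho L .
\]

For $j\le r$, condition (c) follows from Proposition \ref{prop:hilbert} and $D\ge E$. For $j=r+1$, note that $E\ge\max(r,2)$. Hence $(D+i)/(E+i)\ge\rho$ for $1\le i\le r$, and
\[
n^2\binom{D+r}{r}\ge n^2\rho^r\binom{E+r}{r}=E\binom{E+r}{r}\ge\binom{E+r+1}{r+1}.
\]
So Proposition \ref{prop:hilbert} gives (c) in this case as well.

The elements of $\cG$ have degree at most $10drD$ and length at most $W^{4rD}\le V^E$. Therefore (a) and the remaining assumptions hold for
\[
\Delta=\big\lceil 10drD+E\log V+r\log(2\Lambda B^m)\big\rceil,
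\]
which satisfies $\log\Delta\ll L$. Proposition \ref{prop:det} now gives
\[
N(f,B)\le d^2+V^{2s^2}\Delta^{O(s^4)}\le\exp\big(O(r^3\rho L+r^4L)\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:general} with $\rho=2$ and $r=\lceil\log_2A\rceil$. Then $d\rho^{r+1}\ge A$, while $\rho^r\le2A$ and $r\ll\log A$. This gives the first bound. For the second, take $A=\log B$, and note that $(dH)^A\ge B$ because $d\ge3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Take $A=d^\kappa$ in Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Take $r=1$ in Proposition \ref{prop:general}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exp}]
Let $F$ be a primitive integer form defining $C$, and put $f=F(1,T,Y)$. Then $N(C,B)\le N(f,B)+d$. Let $\rho\ge2$ be the least integer with $(dH)^{d\rho^2}\ge B$. If $\rho$ exceeds a suitable absolute constant $\rho_0\ge2$, then Theorem \ref{thm:one} gives
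\[
N(f,B)\le(dH)^{c\rho(1+\log\rho)}\le(dH)^{(\rho-1)^2}\le B^{1/d}.
\]
Otherwise $dH\ge B^{1/(d\rho_0^2)}$. In that case we use the bound
\[
N(C,B)\ll_{d,\varepsilon}B^\varepsilon\big(B^{2/d}H^{-1/d^2}+1\big)
\]
of \cite[Proposition 2.1]{EV}, in the form recalled in \cite[\S1]{HBT}. The corollary follows with $\delta=1/(2\rho_0^2)$.
\end{proof}

\begin{thebibliography}{CDHNV}

\bibitem[BCN]{BCN} G.~Binyamini, R.~Cluckers, D.~Novikov, \emph{Bounds for rational points on algebraic curves, optimal in the degree, and dimension growth}, Int. Math. Res. Not. (2024).

\bibitem[BP]{BP} E.~Bombieri, J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem[Bos]{Bos} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).

\bibitem[CHM]{CHM} L.~Caporaso, J.~Harris, B.~Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. 10 (1997).

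\bibitem[CCDN]{CCDN} W.~Castryck, R.~Cluckers, P.~Dittmann, K.~H.~Nguyen, \emph{The dimension growth conjecture, polynomial in the degree and without logarithmic factors}, Algebra Number Theory 14 (2020).

\bibitem[CDHNV]{CDHNV} R.~Cluckers, P.~D\`ebes, Y.~I.~Hendel, K.~H.~Nguyen, F.~Vermeulen, \emph{Improvements on dimension growth results and effective Hilbert's irreducibility theorem}, arXiv preprint (2023).

\bibitem[Cub]{Cub} \emph{An explicit conditional height bound for perfect cuboids}, arXiv:2612.17510 (2026).

\bibitem[DGH]{DGH} V.~Dimitrov, Z.~Gao, P.~Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021).

\bibitem[EV]{EV} J.~Ellenberg, A.~Venkatesh, \emph{On uniform bounds for rational points on nonrational curves}, Int. Math. Res. Not. (2005).

\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GV]{GV} A.~Gabrielov, N.~Vorobjov, \emph{Complexity of stratifications of semi-Pfaffian sets}, Discrete Comput. Geom. 14 (1995).

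\bibitem[Har]{Har} R.~Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.

\bibitem[HB]{HB} D.~R.~Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).

\bibitem[HBT]{HBT} D.~R.~Heath-Brown, D.~Testa, \emph{Counting rational points on cubic curves}, Sci. China Math. 53 (2010).

\bibitem[HL]{HL} J.~Huang, C.~Liu, \emph{The dimension growth conjecture in degree three}, arXiv:2612.12301 (2026).

\bibitem[Kim]{Kim} M.~Kim, \emph{The motivic fundamental group of $\PP^1\setminus\{0,1,\infty\}$ and the theorem of Siegel}, Invent. Math. 161 (2005).

\bibitem[Nak]{Nak} J.~Nakagawa, \emph{Binary forms and orders of algebraic number fields}, Invent. Math. 97 (1989).

\bibitem[OAI]{OAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, December 2026.

\bibitem[PW]{PW} J.~Pila, A.~J.~Wilkie, \emph{The rational points of a definable set}, Duke Math. J. 133 (2006).

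\bibitem[Rem]{Rem} G.~R\'emond, \emph{Borne polynomiale pour le nombre de points rationnels des courbes}, J. Th\'eor. Nombres Bordeaux 23 (2011).

\bibitem[Sal]{Sal} P.~Salberger, \emph{Counting rational points on projective varieties}, Proc. Lond. Math. Soc. 126 (2023).

\bibitem[Sch]{Sch} W.~M.~Schmidt, \emph{Integer points on curves and surfaces}, Monatsh. Math. 99 (1985).

\bibitem[Woo]{Woo} M.~M.~Wood, \emph{Rings and ideals parameterized by binary $n$-ic forms}, J. Lond. Math. Soc. 83 (2011).

\end{thebibliography}

\end{document}
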